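# The sharp size of the singular set in Llarull's theorem for $L^\infty$ metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Llarull–Listing rigidity theorem on closed spin $n$-manifolds for $L^\infty$ metrics that are smooth outside an arbitrary closed set $S$ with $\mathcal H^{n-3+2/n}(S)=0$. We also show that the exponent $n-3+2/n$ is optimal for every $n\ge3$: the theorem fails for Cantor sets of dimension arbitrarily close to it. The same exponent is sharp for the torus obstruction and for positivity of mass.

## 1. Introduction

Throughout, $n\ge 3$, manifolds are connected, and
$$d_n=n-3+\frac2n=\frac{(n-1)(n-2)}{n}\in(n-3,\,n-2).$$
An *$L^\infty$ metric* on $M^n$ is a measurable metric $g$ that is uniformly equivalent to a smooth complete metric $g_0$. We always assume that $g$ is smooth on $\Omega=M\setminus S$, where $S$ is compact. Hausdorff measures refer to $g_0$. If $\mathcal H^{n-1}(S)=0$, the length distance of $(\Omega,g)$ is comparable to the $g_0$-distance (Lemma 2.1), so it extends to a distance $\operatorname{dist}_g$ on $M$.

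Consider the following setting.

**(H)** $M^n$ is a closed spin manifold, $g$ is an $L^\infty$ metric that is smooth on $\Omega=M\setminus S$, and $f\colon M\to\mathbb S^n$ is a Lipschitz map of nonzero degree that is smooth on $\Omega$.

We ask for which sets $S$ the inequality
$$\mathrm{Sc}_g\ \ge\ n(n-1)\,|\Lambda^2df|\qquad\text{on }\Omega \tag{1.1}$$
forces $f$ to be an isometry up to scaling.

### Previous results

For $S=\emptyset$ this is the theorem of Llarull [Ll] and Listing [Li]. Chu–Lee–Zhu [CLZ] extended Llarull's theorem to finite $S$. Wang–Xie [WX] proved rigidity when $S=f^{-1}(\Sigma)$ is a finite simplicial complex of codimension at least $\frac n2+1$ and $\Sigma$ is a complex with the "wrapping property".

The best result we know of is due to Wang–Wang–Xie [WWX, Theorem 1.3]. It allows $S$ to be a finite Lipschitz embedded simplicial complex of dimension at most $n-3$. It is stated for area non-increasing $f$ and $\mathrm{Sc}_g\ge n(n-1)$.

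The number $d_n$ has appeared in related problems:

- Bi–Zhu [BZ, Theorem D] obstruct positive scalar curvature on a class of enlargeable singular spaces, not necessarily spin, when $S$ has *Assouad* dimension less than $d_n$. They ask whether Hausdorff dimension suffices. They also suggest that $d_n$ is the natural threshold, on the basis of a warped product that is not an $L^\infty$ metric.
- Khuri–Wang–Wang [KWW] prove the positive mass theorem when $S$ has *Minkowski* dimension less than $d_n$.

For tori, [WWX] also treats general closed sets under a Hausdorff dimension bound, provided that some neighbourhood $U$ of $S$ has $\pi_1(U)\to\pi_1(\mathbb T^n)$ not surjective.

### New results

**Theorem A.** *Assume (H), (1.1) and $\mathcal H^{d_n}(S)=0$. Then there is a constant $c>0$ such that $f^*g_{\mathbb S^n}=c^2g$ on $\Omega$ and*
$$\operatorname{dist}_{\mathbb S^n}(f(x),f(y))=c\operatorname{dist}_g(x,y)\qquad\text{for all }x,y\in M.$$

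This contains the sphere theorems of [CLZ], [WX] and [WWX]. It imposes no regularity or topological condition on $S$ or $f(S)$, and it allows dimensions greater than $n-3$. The next theorem shows that the exponent cannot be raised.

**Theorem B.** *Let $s>d_n$.*

1. *There is $\Lambda=\Lambda(n,s)$ with the following property. For every closed Riemannian manifold $(M^n,g_0)$ and every $R>0$, there are a Cantor set $S\subset M$ and a metric $g$, smooth on $M\setminus S$, such that*
$$g_0\le g\le\Lambda g_0\quad\text{and}\quad \mathrm{Sc}_g\ge R\qquad\text{on }M\setminus S.$$
2. *There is a uniformly Euclidean metric on $\mathbb R^n$ that is smooth with $\mathrm{Sc}\ge0$ outside a Cantor set $S$, and whose end is a Schwarzschild end of negative mass.*

*In both cases the Hausdorff, Minkowski and Assouad dimensions of $S$ coincide and are less than $s$.*

Taking $M=\mathbb S^n$, $f=\mathrm{id}$ and $R>n(n-1)$ in part 1 gives the following.

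**Corollary.** *The condition $\mathcal H^s(S)=0$ guarantees rigidity under (H) and (1.1) if and only if $s\le n-3+\frac2n$.*

In particular, codimension greater than two is not enough. Theorem B also shows that the exponent $d_n$ in [BZ] and [KWW] is optimal. Our method reaches the Hausdorff endpoint in those two problems as well.

**Theorem C.** *Let $g$ be an $L^\infty$ metric on $M^n$ that is smooth with $\mathrm{Sc}_g\ge0$ outside a compact set $S$, where $\mathcal H^{d_n}(S)=0$.*

1. *If $M$ is closed and spin and admits a map of nonzero degree to $\mathbb T^n$, then $g$ is Ricci flat on $M\setminus S$.*
2. *If $(M,g)$ is orientable and asymptotically flat with one end, then its ADM mass is nonnegative.*

Part 2 uses the smooth spacetime positive energy theorem. For non-spin manifolds with $n\ge8$ we quote that theorem from the preprints [BW, HKLZ]. No other proof here depends on a preprint.

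We do not treat sets of dimension exactly $d_n$ with positive $\mathcal H^{d_n}$-measure. Removing the spin assumption from Theorem A is open for $n\geq4$ even when $S=\emptyset$; see [WWXZ].

### Method

As in [CLZ, WX, WWX, BZ], we deform $g$ conformally using Green functions. We do not make the metric complete, and we do not make $f$ constant near $S$. We use one finite cover of $S$, with one pole in each ball, and hide the balls behind a potential for the Dirac operator that blows up at finite distance. This is why only the Hausdorff measure of $S$ matters.

Such potentials come from the Callias operator method (see [CZ, WX]) and the shielding principle of [LUY]. The new ingredient is Lemma 4.1, which produces a potential at the critical exponent.

The examples in Theorem B replace the singular sphere of the negative mass Schwarzschild metric (cf. [BJ]) by a cage of small balls, and then iterate this replacement.

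## 2. Preliminaries

Set
$$c_n=\frac{4(n-1)}{n-2},\quad \kappa=\frac{n}{4(n-1)},\quad \theta=\frac n{2(n-1)},\quad a=\frac{n}{(n-1)(n-2)},\quad b=\frac n{n-2}.$$
These constants satisfy
$$2a=\frac{4\theta}{n-2},\qquad a+2\theta=b=\kappa c_n,\qquad b(1-\theta)=\theta,\qquad d_n=n-2-\frac1b. \tag{2.1}$$

Let $\mu_1\ge\dots\ge\mu_n\ge 0$ be the singular values of $df$, so that $|df|=\mu_1$ and $|\Lambda^2df|=\mu_1\mu_2$. Put
$$\sigma_f=\sum_{i\ne j}\mu_i\mu_j\le n(n-1)|\Lambda^2df|,\qquad R_{g,f}=\mathrm{Sc}_g-\sigma_f .$$
For $\tilde g=u^{4/(n-2)}g$ we have
$$u^{4/(n-2)}R_{\tilde g,f}=R_{g,f}-c_n\frac{\Delta_g u}{u}. \tag{2.2}$$
Taking $u=G^\theta$, so that $\tilde g=G^{2a}g$, and using (2.1), we obtain
$$G^{2a}\,\kappa R_{\tilde g,f}=\kappa R_{g,f}-b\theta\,\frac{\Delta_gG}{G}+\theta^2|d\log G|_g^2. \tag{2.3}$$

We use two standard facts about an $L^\infty$ metric on a closed manifold that is smooth outside a closed null set $S$.

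**(E1)** Let $W$ be bounded and smooth on $\Omega$, and let $\lambda_1(g,W)$ be the lowest eigenvalue of the form $\int (c_n|d\varphi|^2+W\varphi^2)\,dV_g$ on $W^{1,2}(M)$. It has an eigenfunction that is continuous and positive on $M$ and smooth on $\Omega$ [GT, Chapter 8].

**(E2)** For $\varepsilon>0$, the Green function $\Gamma$ of $-\Delta_g+\varepsilon$ satisfies
$$c_0\operatorname{dist}_{g_0}(x,y)^{2-n}\le\Gamma(x,y)\le C_0\operatorname{dist}_{g_0}(x,y)^{2-n}$$
for some $c_0,C_0>0$ [LSW, SC]. For $y\in S$, the function $\Gamma(\cdot,y)$ is smooth on $\Omega$ and satisfies $\Delta_g\Gamma=\varepsilon\Gamma$ there.

**Lemma 2.1.** *Let $\Sigma$ be a closed subset of a smooth Riemannian $n$-manifold $X$.*

1. *If $\mathcal H^{n-1}(\Sigma)=0$, then $X\setminus\Sigma$ is dense and connected, and its length distance is the restriction of that of $X$.*
2. *If $X=\mathbb S^n$ and $\mathcal H^{n-2}(\Sigma)=0$, then $X\setminus\Sigma$ is simply connected.*
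3. *If $X$ is closed and $\mathcal H^{n-2}(\Sigma)=0$, there are Lipschitz functions $0\le\chi_j\le1$ with compact support in $X\setminus\Sigma$ such that $\chi_j\to1$ on $X\setminus\Sigma$ and $\int|d\chi_j|^2\to0$.*

*Proof.* Let $Y\subset\mathbb R^n$ be a Lipschitz image of a $j$-disc, and let $E\subset\mathbb R^n$ satisfy $\mathcal H^{n-j}(E)=0$. For $r\le1$, the $r$-neighbourhood of $Y$ has volume $O(r^{n-j})$. Covering $E$ by small balls shows that the difference set $E-Y$ is Lebesgue null. So almost every translate of $Y$ misses $E$.

For part 1, subdivide a path into pieces lying in charts, and move the subdivision points off $\Sigma$. Translate each piece slightly so that it misses $\Sigma$, and reconnect the pieces by short segments.

For part 2, a smooth disc spanning a loop in $\mathbb S^n\setminus\Sigma$ omits a point, because $n\ge3$. Translate the disc slightly in a stereographic chart.

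For part 3, cover $\Sigma$ by finitely many balls $B(x_i,r_i)$ with $\sum r_i^{n-2}$ small. Take the minimum of the standard cutoffs that vanish on $B(x_i,r_i)$ and equal $1$ outside $B(x_i,2r_i)$. ∎

## 3. An index obstruction on smooth closed manifolds

**Proposition 3.1.** *Let $\mathcal B\subset\mathbb S^n$ be an open ball of radius less than $\pi$. There is a constant $C_{\mathcal B}$ with the following property. Let $(M^n,g)$ be a smooth closed spin manifold, and let $f\colon M\to\mathbb S^n$ be smooth of nonzero degree. Let $h\ge0$ be a Lipschitz function with $f(\operatorname{supp}h)\cap\mathcal B=\emptyset$. Then*
$$Q(g,f,h):=\kappa R_{g,f}+h^2-|dh|-C_{\mathcal B}\,h\,|df|$$
*is not positive almost everywhere.*

*Proof.* Let $K=\mathbb S^n\setminus\mathcal B$, which is a closed disc.

*The estimate.* Let $E,F$ be Hermitian bundles over $\mathbb S^n$ with metric connections whose curvatures have norm at most $\frac12$ on orthonormal pairs of vectors. Let $V\colon E|_K\to F|_K$ be a smooth unitary isomorphism with $n|\nabla V|\le C_{\mathcal B}$. Let $D_E,D_F$ be the Dirac operators of $M$ twisted by $f^*E,f^*F$. Writing $V$ also for its pullback, set
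$$\mathcal D=\begin{pmatrix}D_E&0\\0&-D_F\end{pmatrix},\qquad \Phi=\begin{pmatrix}0&hV^*\\hV&0\end{pmatrix}.$$

Evaluate the twisting term in the Lichnerowicz formula [LM, II.8.17] in a singular value basis of $df$. Its norm is at most $\frac12\sum_{i<j}\mu_i\mu_j=\sigma_f/4$. Hence
$$\int|\mathcal D\psi|^2\ge\int|\nabla\psi|^2+\frac14\int R_{g,f}|\psi|^2 .$$
Since $|\nabla\psi|^2\ge\frac1n|\mathcal D\psi|^2$, this gives $\int|\mathcal D\psi|^2\ge\kappa\int R_{g,f}|\psi|^2$.

The anticommutator $\mathcal D\Phi+\Phi\mathcal D$ is off-diagonal. Up to sign and adjoint, its entries are
$$D_F\,hV-hV\,D_E=\mathrm{cl}(dh)\otimes V+h\sum_i\mathrm{cl}(e_i)\otimes\nabla_{f_*e_i}V,$$
where $\mathrm{cl}$ denotes Clifford multiplication. So its norm is at most $|dh|+C_{\mathcal B}h|df|$. Since $\Phi^2=h^2$, every $\psi\in W^{1,2}$ satisfies
$$\int|(\mathcal D+\Phi)\psi|^2\ge\int Q(g,f,h)\,|\psi|^2 .$$
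It therefore suffices to choose $(E,F,V)$ so that $\mathcal D+\Phi$ has a kernel.

*Even $n$.* Let $E,F$ be the two half-spinor bundles of $\mathbb S^n$. Their curvature on an orthonormal pair $X,Y$ is $\pm\frac12\mathrm{cl}(X)\mathrm{cl}(Y)$. They have equal rank and $K$ is contractible, so a unitary isomorphism $V$ exists. Its choice fixes $C_{\mathcal B}$.

Let $\omega$ be the chirality operator of $M$. Then $\mathcal D+\Phi$ is odd for the grading $\operatorname{diag}(\omega,-\omega)$. Since $\Phi$ is bounded, the Atiyah–Singer theorem shows that its index is
$$\operatorname{ind}D_E-\operatorname{ind}D_F=\int_M\hat A(M)\,f^*(\operatorname{ch}E-\operatorname{ch}F)=\pm2\deg f\ne0 .$$

*Odd $n$.* We use spectral flow, as in [LSuW, WX]. Clifford multiplication between the two half-spinor spaces of $\mathbb R^{n+1}$ defines a map $\gamma\colon\mathbb S^n\to U(N)$. This map generates $K^1(\mathbb S^n)$ and is the restriction of a linear map.

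For $t\in[0,1]$, let $E_t$ be the trivial bundle $\mathbb C^N$ with connection $d+t\alpha$, where $\alpha=\gamma^{-1}d\gamma$. Its curvature is $-t(1-t)[\alpha(X),\alpha(Y)]$. Since $\alpha(X)$ is unitary for a unit vector $X$, this has norm at most $\frac12$ on orthonormal pairs. Let $F=E_0$. Since $K$ is contractible and $U(N)$ is connected, there is a smooth family $V_t\colon K\to U(N)$ with $V_0=1$ and $V_1=\gamma|_K$. Choose $C_{\mathcal B}$ so that it works for all $t$.

The resulting operators $\mathcal D_t+\Phi_t$ at $t=0$ and $t=1$ are conjugate by $\operatorname{diag}(\gamma\circ f,1)$. This remains true when $h$ is replaced by $\tau h$ for $\tau\in[0,1]$. So the spectral flow of the family is independent of $\tau$. For $\tau=0$ it is the spectral flow of $D_{E_t}$, which equals
$$\pm\int_M\hat A(M)f^*\operatorname{ch}(\gamma)=\pm\deg f\ne0$$
by [Ge]. Hence some $\mathcal D_t+\Phi_t$ has a kernel. ∎

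## 4. The shielding lemma

In this section $g$ is smooth on $\Omega=M\setminus S$, and $g_0$ is scaled so that $g_0\le g$. Balls are taken with respect to $g_0$, and norms with respect to $g$.

**Lemma 4.1.** *For $\delta>0$ and $L\ge0$ there is $A=A(n,\delta,L)$ with the following property. Let $S$ be covered by finitely many balls $B(x_i,r_i)$ with $r_i\le1$. Let $G>0$ be smooth on $\Omega$, and suppose that for each $i$*
$$G^b\ge A/r_i\qquad\text{on }B(x_i,4r_i)\setminus S. \tag{4.1}$$
*Put $Z=\bigcup_i\overline B(x_i,2r_i)$. Then there is a continuous function $k\colon M\to[0,\infty]$ with $k^{-1}(\infty)=Z$ such that, on $M\setminus Z$, the function $k$ is locally Lipschitz, vanishes where $G\le2$, and satisfies*
$$G^a|dk|\ \le\ \delta+\theta^2|d\log G|^2+(G^ak-L)_+^2\qquad\text{a.e.} \tag{4.2}$$

*Proof.* *A function of $G$.* Let $H(t)=0$ for $t\le\log2$, and continue $H$ for $t\geq\log2$ as the solution of
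$$H'=aH+2\theta\sqrt{\delta+(H-L)_+^2}.$$
The right side is globally Lipschitz in $H$, so $H$ exists for all $t$. For $t>\log 2$ we have $H'\ge2\theta\sqrt\delta$, so $H\to\infty$. We also have $H'\ge b(H-L)$, because $a+2\theta=b$. Hence there are $c>0$ and $t_1>\log2$, depending only on $n,\delta,L$, such that
$$H(t)\ge\max\{2L,\ ce^{bt}\}\qquad\text{for }t\ge t_1. \tag{4.3}$$

Put $k_0=G^{-a}H(\log G)$. Where $G>2$,
$$G^a|dk_0|=(H'-aH)\,|d\log G|=2\theta|d\log G|\sqrt{\delta+(G^ak_0-L)_+^2}.$$
The inequality $2xy\le x^2+y^2$ shows that $k_0$ satisfies (4.2) there. On $\{G\le2\}$ we have $dk_0=0$ a.e., so (4.2) holds there too.

*Blow-up at each ball.* Choose $A$ with $A\ge e^{bt_1}$ and $cA>4$. Let $G_i=(A/r_i)^{1/b}$ and $\varrho_i=\operatorname{dist}_{g_0}(\cdot,x_i)$. On $B(x_i,4r_i)\setminus S$ we have $G\ge G_i\ge e^{t_1}$. So (4.3) gives
$$G^ak_0\ge2L,\qquad k_0\ge cG_i^{\,b-a}>\frac{4}{G_i^ar_i} \tag{4.4}$$
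on this set. On $\{2r_i<\varrho_i<4r_i\}$ define
$$k_i=\frac{4}{G_i^a(\varrho_i-2r_i)}.$$
Set $k_i=\infty$ on $\{\varrho_i\le 2r_i\}$ and $k_i=0$ on $\{\varrho_i\ge4r_i\}$. By (4.4), $k_i<k_0$ on $\{3r_i\le\varrho_i<4r_i\}\setminus S$. Hence $\max(k_0,k_i)$ is locally Lipschitz on $M\setminus Z$.

Where $k_i>k_0$, we have $G\ge G_i$ and $G^ak_i\ge2L$. Since $|d\varrho_i|\le1$, at almost every such point of $M\setminus Z$ we get
$$G^a|dk_i|\le\tfrac14G^aG_i^ak_i^2\le\tfrac14(G^ak_i)^2\le(G^ak_i-L)^2 .$$

Let $k=\max(k_0,\max_ik_i)$ on $M\setminus Z$, and let $k=\infty$ on $Z$. Two locally Lipschitz functions have the same differential almost everywhere on the set where they agree. So $k$ satisfies (4.2). The other properties follow directly from the construction. ∎

## 5. Proof of Theorem A

We first prove a spectral inequality that needs no curvature assumption.

**Theorem 5.1.** *Assume (H) and $\mathcal H^{d_n}(S)=0$. If $W$ is bounded and smooth on $\Omega$ and $W\le R_{g,f}$, then $\lambda_1(g,W)\le0$.*

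*Proof.* Suppose that $\lambda_1(g,W)>0$. The set $f(S)$ is compact and null, so there is a small ball $\mathcal B$ whose closure misses it. Write $C=C_{\mathcal B}$.

**Step 1: extra curvature near $S$.** Let $P=\kappa^{-1}C^2\sup_\Omega|df|_g^2$. Since $\lambda_1(g,W)>0$ and $W$ is bounded, the form in (E1) is coercive on $W^{1,2}(M)$. By the Sobolev inequality it dominates a positive multiple of $\|\varphi\|_{L^{2n/(n-2)}}^2$.

Choose a smooth function $\chi\colon M\to[0,1]$ equal to $1$ on an open neighbourhood $N$ of $S$, where $f(\overline N)\cap\overline{\mathcal B}=\emptyset$. Since $S$ is null, we can make $\|\chi\|_{L^{n/2}}$ as small as we like. By Hölder's inequality we can therefore arrange that
$$\lambda:=\lambda_1(g,W-P\chi)>0.$$

Let $v$ be the corresponding positive eigenfunction, and let $g_1=v^{4/(n-2)}g$. This is again an $L^\infty$ metric that is smooth on $\Omega$. By (2.2),
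$$\kappa R_{g_1,f}\ge v^{-4/(n-2)}\kappa(\lambda+P\chi)\ge\kappa\lambda\, v^{-4/(n-2)}+\chi\,C^2|df|_{g_1}^2 .$$
Rename $g_1$ as $g$, and put $\ell=C|df|_g$ and $L=\sup_\Omega\ell<\infty$. Then for some $\delta>0$,
$$\kappa R_{g,f}\ge3\delta+\mathbf 1_N\,\ell^2\qquad\text{on }\Omega. \tag{5.1}$$

**Step 2: the conformal factor.** Scale $g_0$ so that $g_0\le g$. Let $A=A(n,\delta,L)$ be given by Lemma 4.1. Let $\Gamma$ be the Green function in (E2) with $\varepsilon=\delta/(b\theta)$.

Since $S$ is compact and $\mathcal H^{d_n}(S)=0$, we can cover $S$ by finitely many balls $B(x_i,r_i)$ with $x_i\in S$ and with $\sum_ir_i^{d_n}$ as small as we like. Define
$$G=1+\frac{4^{n-2}A^{1/b}}{c_0}\sum_ir_i^{d_n}\,\Gamma(\cdot,x_i).$$
On $B(x_i,4r_i)\setminus S$, (E2) and (2.1) give
$$G\ge A^{1/b}r_i^{\,d_n+2-n}=(A/r_i)^{1/b}.$$
This is (4.1), and it is the step that determines the exponent $d_n$.

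The set $N$ and the constants $A,c_0,C_0$ were fixed before the cover was chosen. So if $\sum r_i^{d_n}$ is small enough, then $G<2$ on $M\setminus N$ and every $B(x_i,4r_i)$ lies in $N$. Moreover $b\theta\,\Delta_gG\le\delta G$ on $\Omega$.

Let $k$ and $Z$ be given by Lemma 4.1. Put $\tilde g=G^{2a}g$ and $y=G^ak$. By (2.3) and (5.1), almost everywhere on $M\setminus Z$,
$$G^{2a}Q(\tilde g,f,k)\ \ge\ 2\delta+\theta^2|d\log G|_g^2+\big(\mathbf 1_N\ell^2+y^2-\ell y\big)-G^a|dk|_g .$$
Outside $N$ we have $y=0$. On $N$ we have $\ell^2+y^2-\ell y\ge(y-\ell)^2\ge(y-L)_+^2$. So (4.2) yields
$$Q(\tilde g,f,k)\ge\delta\, G^{-2a}>0\qquad\text{a.e. on }M\setminus Z. \tag{5.2}$$

**Step 3: smoothing inside $Z$.** The set $S$ lies in the interior of $Z$. Choose any smooth metric $\hat g$ on $M$ that equals $\tilde g$ outside $Z$. Choose a smooth map $\hat f$ that equals $f$ outside $Z$ and is so close to $f$ in $C^0$ that $\deg\hat f=\deg f$ and $\hat f(\overline N)\cap\mathcal B=\emptyset$. Then choose $T>0$ so large that
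$$\kappa R_{\hat g,\hat f}+T^2-C\,T\,|d\hat f|_{\hat g}\ge1\qquad\text{on }\overline N .$$

The function $h=\min(k,T)$ is Lipschitz on $M$ and supported in $\overline N$. On $\{k\ge T\}$ we have $dh=0$ a.e., so $Q(\hat g,\hat f,h)\ge1$ a.e. there. On $\{k<T\}\subset M\setminus Z$, (5.2) gives $Q(\hat g,\hat f,h)>0$ a.e. This contradicts Proposition 3.1. ∎

*Proof of Theorem A.* Our treatment of the equality case adapts [WX, Lemma 2.1].

By (1.1), the continuous function $R_{g,f}$ is nonnegative on $\Omega$. If it were positive somewhere, we could choose a nonzero $W\in C_c^\infty(\Omega)$ with $0\le W\le R_{g,f}$. Then $\lambda_1(g,W)>0$, contrary to Theorem 5.1. Therefore
$$\mathrm{Sc}_g=n(n-1)\mu_1\mu_2=\sum_{i\ne j}\mu_i\mu_j\qquad\text{on }\Omega .$$
So all products $\mu_i\mu_j$ with $i\ne j$ are equal. Since $n\ge3$, it follows that $\mu_1=\dots=\mu_n$ wherever $\mu_n>0$.

The function $v=\mu_n^{(n-2)/2}$ is bounded and continuous on $\Omega$. The open set $O=\{v>0\}$ is nonempty by Sard's theorem, because $f$ is onto and $f(S)$ is null. On $O$, the function $v$ is smooth, and
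$$f^*g_{\mathbb S^n}=v^{4/(n-2)}g,\qquad \mathrm{Sc}_g=n(n-1)v^{4/(n-2)}.$$
The conformal change formula for scalar curvature now gives $\Delta_gv=0$ on $O$.

For $\epsilon>0$ let $v_\epsilon=(v-\epsilon)_+$. Let $\chi_j$ be the cutoffs for $S$ from Lemma 2.1. Testing the equation against $\chi_j^2v_\epsilon$, which has compact support in $O$, gives
$$\int\chi_j^2|dv_\epsilon|^2\le4\sup v^2\int|d\chi_j|^2\longrightarrow0 .$$
Since $\Omega$ is connected, each $v_\epsilon$ is constant. So $v$ is a positive constant. After scaling $g$, the map $f\colon\Omega\to\mathbb S^n$ is a local isometry.

Let $\Sigma=f(S)$ and $S'=f^{-1}(\Sigma)$. Both sets are compact and $\mathcal H^{n-2}$-null, since $f$ is Lipschitz and is a local isometry off $S$. The map
$$f\colon M\setminus S'\to\mathbb S^n\setminus\Sigma$$
is a proper local isometry, hence a covering. By Lemma 2.1 its domain is connected and its target is simply connected. So it is a Riemannian isometry.

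Apply Lemma 2.1(1) in $(\Omega,g)$ and in $\mathbb S^n$. It shows that $\operatorname{dist}_{\mathbb S^n}(f(x),f(y))=\operatorname{dist}_g(x,y)$ for $x,y$ in the dense set $M\setminus S'$. By continuity this holds on all of $M$. ∎

## 6. Proof of Theorem B

Write $g_E$ for the Euclidean metric, $B=\{|x|<1\}$ and $B'=\{|x|<9/10\}$. The metric $u^{4/(n-2)}g_E$ has positive scalar curvature exactly where $\Delta u<0$.

**Lemma 6.1.** *Let $u_-,u_+$ be smooth near a round sphere in $\mathbb R^n$. Suppose that $u_-=u_+$ and $\partial_ru_->\partial_ru_+$ on the sphere, where $r$ is the distance from its centre. Consider the function equal to $u_-$ inside and $u_+$ outside. By an arbitrarily $C^0$-small change in an arbitrarily thin collar, it can be made into a smooth function $u$ with $\Delta u\le\max(\Delta u_-,\Delta u_+)$ in the collar.*

*Proof.* Near the sphere the given function is $\min(u_-,u_+)$. Let $\beta$ be smooth and convex, with $\beta(t)=|t|$ for $|t|\ge\epsilon$, where $\epsilon$ is small. Put $u=\frac12\big(u_-+u_+-\beta(u_--u_+)\big)$. Then $|\beta'|\le1$ and
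$$\Delta u=\tfrac{1-\beta'}2\Delta u_-+\tfrac{1+\beta'}2\Delta u_+-\tfrac12\beta''|\nabla(u_--u_+)|^2 ,$$
which proves the claim. ∎

If $u_\pm$ are given only on their own sides, smooth up to the sphere, we first extend them smoothly across it.

**Proposition 6.2.** *For every $s>d_n$ there are a self-similar Cantor set $K'\subset B'$ of dimension less than $s$ and a smooth metric $g_*$ on $\overline B\setminus K'$ such that:*

1. *$g_*$ is uniformly equivalent to $g_E$, and $\inf\mathrm{Sc}_{g_*}>0$;*
2. *near $\partial B$ we have $g_*=u^{4/(n-2)}g_E$ with $\Delta u<0$, and on $\partial B$ we have $u=1$ and $\partial_ru>0$.*

*Proof.* In Step 1, the constants $C,C_1,c_1$ depend only on $n$.

**Step 1: a cage of small balls.** Let $\rho>0$ be small. Let $x_1,\dots,x_m$ be a maximal $8\rho$-separated subset of the sphere $\{|x|=\frac12\}$. Then $m\le C\rho^{1-n}$, and the balls $\overline B(x_j,2\rho)$ are disjoint subsets of $B'$. Put
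$$T_jx=x_j+\rho x,\qquad P=\overline B\setminus\bigcup_jT_jB.$$

Let $w_0$ be harmonic on $P$, equal to $1$ on $\partial B$ and to $0$ on the spheres $T_j\partial B$. Extended by zero, $w_0$ is subharmonic on $B$. Let $q=\max_{|x|=1/2}w_0$. By the maximum principle, $w_0\le q$ for $|x|\le\frac12$, and
$$w_0\le q+(1-q)\zeta(|x|)\quad\text{for }\tfrac12\le|x|\le1,\qquad\text{where }\ \zeta(r)=\frac{2^{n-2}-r^{2-n}}{2^{n-2}-1}. \tag{6.1}$$
In particular, $w_0\le q+C\rho$ for $|x|\le\frac12+9\rho$.

Choose $x$ with $|x|=\frac12$ and $w_0(x)=q$. The ball $B(x,9\rho)$ contains some $T_jB$, on which $w_0=0$. The mean value inequality gives
$$q\le(1-9^{-n})(q+C\rho).$$
After enlarging $C$, we conclude that $q\le C\rho$ and that $w_0\le C\rho$ on each $\overline B(x_j,2\rho)$.

Now compare $w_0$ with a radial harmonic function on each annulus $\rho\le|x-x_j|\le2\rho$, and use (6.1) at $\partial B$. For small $\rho$ this gives
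$$\partial_\nu w_0<C_1\ \text{ on }T_j\partial B,\qquad \partial_rw_0>c_1>0\ \text{ on }\partial B, \tag{6.2}$$
where $\nu$ points away from $x_j$.

Let $w$ solve $-\Delta w=\eta$ on $P$ with the same boundary values as $w_0$. Choose the constant $\eta>0$, depending on $\rho$, so small that (6.2) also holds for $w$. Note that $w\ge0$.

**Step 2: iteration.** Put $t=2C_1\rho/c_1$, which is less than $\frac12$ for small $\rho$. Define $u^0=t+(1-t)w$ on $P$.

For a finite word $I$ in the letters $1,\dots,m$, let $T_I$ be the corresponding composition of the maps $T_j$. Let $K$ be the attractor of these maps. Then $\overline B\setminus K=\bigcup_IT_IP$. Since $u^0=1$ on $\partial B$ and $u^0=t$ on $T_j\partial B$, the rule
$$u^0\circ T_j=t\,u^0$$
extends $u^0$ to a positive continuous function on $\overline B\setminus K$. It is smooth with $\Delta u^0<0$ on each $T_IP$.

At $T_j\partial B$, the radial derivative of $u^0$ from outside is less than $C_1$. The radial derivative from inside is greater than $\frac t\rho\cdot\frac{c_1}2=C_1$. So Lemma 6.1 applies. It gives a function $e$, supported in $\bigcup_jT_j\{\frac9{10}<|x|<\frac{11}{10}\}$, such that $u^0+e$ is smooth and positive with negative Laplacian on these collars. Set
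$$u=u^0+\sum_It^{|I|}\,e\circ T_I^{-1},$$
where the sum includes the empty word. The summands have disjoint supports. Hence $u$ is smooth and positive on $\overline B\setminus K$, it satisfies $\Delta u<0$, and
$$u\circ T_j=t\,u\qquad\text{on }B'\setminus K. \tag{6.3}$$

**Step 3: change of coordinates.** The metric $u^{4/(n-2)}g_E$ degenerates at $K$. By (6.3), each $T_j$ scales its lengths by the factor
$$\lambda=\rho\,t^{2/(n-2)}=(2C_1/c_1)^{2/(n-2)}\rho^{\,n/(n-2)}<\rho .$$
We pass to coordinates in which the Euclidean scaling factor is also $\lambda$.

Let $T_j'x=x_j+\lambda x$, let $K'$ be the attractor of these maps, and let $P'=\overline B\setminus\bigcup_jT_j'B$. A radial stretch about each $x_j$ gives a diffeomorphism $F_0\colon P'\to P$ that is the identity outside $\bigcup_jB(x_j,2\rho)$ and equals $T_j(T_j')^{-1}$ near $T_j'\partial B$. Define
$$F=T_I\circ F_0\circ(T_I')^{-1}\qquad\text{on }T_I'P'.$$
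Near each interface $T_I'\partial B$, both adjacent formulas equal $T_I(T_I')^{-1}$. So $F\colon\overline B\setminus K'\to\overline B\setminus K$ is a diffeomorphism. It is the identity outside $B'$, and $F\circ T_j'=T_j\circ F$.

Put $g_*=F^*(u^{4/(n-2)}g_E)$. Property 2 holds by construction. By (6.3), $(T_j')^*g_*=\lambda^2g_*$ on $B'\setminus K'$. For $x\in B'\setminus K'$, the coefficient matrix and the scalar curvature therefore satisfy
$$g_*(T_j'x)=g_*(x),\qquad \mathrm{Sc}_{g_*}(T_j'x)=\lambda^{-2}\,\mathrm{Sc}_{g_*}(x).$$
Finitely many applications of these identities reduce any point of $\overline B\setminus K'$ to a point of the compact set $\overline B\setminus\bigcup_jT_j'B'$. On that set $g_*$ is smooth with positive scalar curvature. This proves property 1.

Finally, the sets $T_j'\overline B$ are disjoint. So $K'$ is an Ahlfors regular Cantor set [Hu], and its Hausdorff, Minkowski and Assouad dimensions all equal
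$$\frac{\log m}{\log(1/\lambda)}\le\frac{(n-1)\log(1/\rho)+O(1)}{\frac n{n-2}\log(1/\rho)-O(1)}.$$
As $\rho\to0$, the right side tends to $(n-1)(n-2)/n=d_n<s$. ∎

*Proof of Theorem B.* Fix $g_*$ and $u$ from Proposition 6.2, and let $p=\min_{\partial B}\partial_ru>0$.

*Part 2.* Outside $B$ use the harmonic conformal factor $1+\beta(1-|x|^{2-n})$, where $0<(n-2)\beta<p$. Smooth the junction by Lemma 6.1. The resulting metric has $\mathrm{Sc}\ge0$ off $K'$. Near infinity its conformal factor is a constant multiple of $1-\frac{\beta}{1+\beta}|x|^{2-n}$, so the end is Schwarzschild with negative mass.

*Part 1.* Let $\gamma=\epsilon^{-2}g_0$ with $\epsilon$ small. Choose a maximal $8$-separated set $\{z_i\}$ in $(M,\gamma)$, and let $r_i=\operatorname{dist}_\gamma(\cdot,z_i)$. In normal coordinates on $\{r_i\le10\}$, we have $\gamma-g_E=O(\epsilon^2)$ in $C^2$.

By a cutoff in the disjoint balls $\{r_i<3\}$, we obtain a metric $\gamma'$ that equals $g_E$ on each $\{r_i\le2\}$ and satisfies $\gamma'-\gamma=O(\epsilon^2)$ in $C^2$. In particular $\mathrm{Sc}_{\gamma'}=O(\epsilon^2)$.

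On $Y=M\setminus\bigcup_i\{r_i<1\}$, solve $-\Delta_{\gamma'}V=1$ with $V=0$ on $\partial Y$. Put $C_2=9^{n+2}$ and $\beta_i=C_2(1-r_i^{-n})$. In Euclidean space $\Delta r^{-n}=2n\,r^{-n-2}$. So for small $\epsilon$ we have $-\Delta_{\gamma'}\beta_i>1$ on $\{1\le r_i\le9\}$.

We claim that $V\le\min_i\beta_i$. Otherwise $V-\min_i\beta_i$ has a positive maximum at an interior point $x$. Let $z_i$ be a centre nearest to $x$, so that $r_i(x)\le8$. Then $V-\beta_i$ has a local maximum at $x$, although its Laplacian is positive there. This contradiction proves the claim. It follows that
$$0\le V\le C_2\ \text{ on }Y,\qquad \partial_{r_i}V\le nC_2\ \text{ on }\{r_i=1\}.$$

Fix $\eta>0$, independent of $\epsilon$, with $nC_2\eta<p$. On $Y$ use the metric $(1+\eta V)^{4/(n-2)}\gamma'$. Its scalar curvature is
$$(1+\eta V)^{-\frac{n+2}{n-2}}\big(c_n\eta+O(\epsilon^2)\big).$$
On each ball $\{r_i\le1\}$ use $g_*$, and smooth the junctions by Lemma 6.1. In sufficiently thin collars, the smoothed conformal factor lies in $[\frac12,2]$, and its Laplacian is bounded above by a negative constant independent of $\epsilon$.

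We obtain a metric $g'$ that is smooth outside a finite disjoint union $S$ of copies of $K'$. For all small $\epsilon$ it satisfies
$$C^{-1}\gamma\le g'\le C\gamma,\qquad \mathrm{Sc}_{g'}\ge c>0,$$
where $c$ and $C$ depend only on $n$ and $s$. Then $g=C\epsilon^2g'$ satisfies $g_0\le g\le C^2g_0$ and $\mathrm{Sc}_g\ge c/(C\epsilon^2)$. The last quantity exceeds $R$ for small $\epsilon$. ∎

## 7. Proof of Theorem C

*Part 1.* Let $g'$ be any $L^\infty$ metric on $M$ that is smooth on $\Omega$. Let $W\in C_c^\infty(\Omega)$ satisfy $W\le\mathrm{Sc}_{g'}$. We claim that
$$\lambda_1(g',W)\le0. \tag{7.1}$$

Suppose instead that $\lambda=\lambda_1(g',W)>0$. Pull back a large finite cover of $\mathbb T^n$, as in [GL]. This gives a connected finite cover of $M$ with a smooth map $f$ to $\mathbb S^n$ of nonzero degree such that $\sigma_f\le\lambda/2$ for the lifted metric. The positive eigenfunction lifts, so the lowest eigenvalue on the cover is still $\lambda$. Theorem 5.1, applied to the lift of $W-\lambda/2$, gives a contradiction. This proves (7.1).

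As in the proof of Theorem A, (7.1) implies that $\mathrm{Sc}_g\equiv0$ on $\Omega$.

Suppose that $\mathrm{Ric}_g\not\equiv0$. Choose $0\le\chi\in C_c^\infty(\Omega)$ with $\int\chi|\mathrm{Ric}_g|^2>0$, and let $g_t=g-t\chi\,\mathrm{Ric}_g$. Then $W_t=\mathrm{Sc}_{g_t}$ lies in $C_c^\infty(\Omega)$, and
$$|W_t|\le Ct,\qquad \int W_t\,dV_{g_t}=t\int\chi|\mathrm{Ric}_g|^2dV_g+O(t^2).$$
Write $\varphi=\bar\varphi+\varphi_0$, where $\bar\varphi$ is the $g_t$-mean of $\varphi$. By the Poincaré inequality, for small $t>0$,
$$\int \big(c_n|d\varphi|^2+W_t\varphi^2\big)\,dV_{g_t}\ \ge\ (c-Ct)\|\varphi_0\|_2^2+ct\,\bar\varphi^2-Ct\,|\bar\varphi|\,\|\varphi_0\|_2 .$$
The right side is positive definite for small $t>0$. This contradicts (7.1).

*Part 2.* By asymptotically flat we mean that, on the end, $g-g_E=O(|x|^{-\tau})$ for some $\tau>\frac{n-2}2$, with corresponding decay of derivatives, and that $\mathrm{Sc}_g=O(|x|^{-n-\tau'})$ for some $\tau'>0$.

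We use the following case of the spacetime positive energy theorem. Let $\hat g$ be a smooth complete asymptotically flat metric, and let $\mathsf k$ be a smooth compactly supported symmetric $2$-tensor satisfying
$$\tfrac12\big(\mathrm{Sc}_{\hat g}+(\operatorname{tr}\mathsf k)^2-|\mathsf k|^2\big)\ge|\operatorname{div}\mathsf k-d\operatorname{tr}\mathsf k|. \tag{7.2}$$
Then $\hat g$ has nonnegative ADM mass. See [SY] for $n=3$, [Wi] for the spinor proof, [Ei] for $n\le7$, and [BW, HKLZ] in general.

As in [LLU], we encode a potential by a pure trace tensor. For $\mathsf k=\frac2nh\hat g$, inequality (7.2) is exactly
$$\kappa\,\mathrm{Sc}_{\hat g}+h^2-|dh|\ge0. \tag{7.3}$$
Recall also that a conformal factor tending to $1$ changes the mass by a dimensional multiple of its flux at infinity.

Let $N$ be a relatively compact open neighbourhood of $S$. Choose $0\le\chi\in C_c^\infty(M)$ with $\chi=1$ on $N$. Let $v$ be the bounded positive solution of $-\Delta_gv=\chi$ that decays at infinity. Replacing $g$ by $(1+\epsilon v)^{4/(n-2)}g$ keeps $\mathrm{Sc}\ge0$ and changes the mass by $O(\epsilon)$. So it suffices to treat the case where $\kappa\,\mathrm{Sc}_g\ge3\delta>0$ on $N\setminus S$.

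Carry out Steps 2 and 3 of the proof of Theorem 5.1 with $f$ constant and $L=0$. For $\Gamma$, use the decaying Green function of $-\Delta_g$. For poles in $S$, it satisfies the bounds in (E2) and has unit flux at infinity. Now $\Delta_gG=0$ on $\Omega$. We obtain a smooth asymptotically flat metric $\hat g$ and a Lipschitz function $h$ with compact support in $N$, with the following properties:

- The left side of (7.3) is bounded below by a positive constant a.e. on $N$.
- Outside $N$ we have $\hat g=G^{2a}g$, so $\mathrm{Sc}_{\hat g}\ge0$ there by (2.3).
- The masses of $\hat g$ and $g$ differ by $O(\sum_ir_i^{d_n})$.

Since $\kappa\,\mathrm{Sc}_{\hat g}+h^2$ is continuous, a sufficiently fine mollification of $h$ inside $N$ still satisfies (7.3). So $\hat g$ has nonnegative mass. Letting $\sum_ir_i^{d_n}\to0$ completes the proof. ∎
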